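\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Tr}{\on{Tr}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\ad}{\on{ad}}
\newcommand{\vol}{\on{vol}}
\newcommand{\supp}{\on{supp}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
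\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bd}{\mathbf d}

\begin{document}

\title{The analytic Langlands correspondence for real curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an adjoint simple group and $X$ a curve of genus greater than one, both defined over $\R$. We show that the quantum Hitchin Hamiltonians on the moduli space of real $G$-bundles have a canonical self-adjoint extension with discrete spectrum. When $X$ has no real points we prove the description of the spectrum predicted by Gaiotto and Witten. The Hecke eigenspaces are lines, and they correspond bijectively to opers on $X$ with a descent of the monodromy to the non-orientable quotient surface. The proof is by base change from $\R$ to $\CC$, which we obtain by comparing a trace formula with a twisted one. On the way we prove, for adjoint groups, the correspondence for complex curves conjectured by Etingof, Frenkel and Kazhdan.
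\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The analytic Langlands correspondence}

Let $X$ be a complex projective curve and $G$ a simple group. The quantum Hitchin Hamiltonians are the global differential operators on a square root of the canonical bundle of $\Bun_G$. Beilinson and Drinfeld \cite{BD} identified the algebra $D_G$ of these operators with the algebra of functions on the space of opers for the dual group. Developing a proposal of Teschner \cite{T}, Etingof, Frenkel and Kazhdan \cite{EFK1} turned this into a spectral problem in a Hilbert space of half-densities. They conjectured that the spectrum is discrete and is given by opers with real monodromy. They proved this for $GL_1$, and for $SL_2$ on $\mathbb P^1$ with four marked points. In \cite{EFK2} they added Hecke operators, which make sense over any local field.

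The field $\R$ presents an additional difficulty. Over $\CC$, an eigenfunction is a Hermitian form on a Hecke eigensheaf, so the geometric Langlands correspondence supplies candidates. Over $\R$ this construction is not available. Gaiotto and Witten \cite[Sect.~6]{GW} used gauge theory to predict the spectrum for real curves without real points; see also \cite[Sect.~4]{EFK4}. The goal of this paper is to prove their prediction for all real forms of all adjoint simple groups.

\subsection{Operators on $\cH$}

Let $F$ be $\R$ or $\CC$. Let $X$ be a smooth projective geometrically connected curve over $F$ of genus $g_X>1$, and $G$ an absolutely simple $F$-group of adjoint type. The dual group $G^\vee$ is simply connected. We fix a pinning of it and denote its center by $Z^\vee$. The pinned Chevalley involution is written $*$; it acts on weights by $\la^*=-w_0\la$, and it acts on opers. For $F=\R$, let $\tau$ be the antiholomorphic involution of $X(\CC)$, and $\theta$ the pinned involution (possibly trivial) given by the inner class of $G$.

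Write $\Bun=\Bun_G$, and let $K$ be its canonical bundle. Let $\Bun^\circ$ be the variety of stable bundles without automorphisms, $M=\Bun^\circ(F)$, and $\cH$ the Hilbert space of square-integrable half-densities on $M$. Put
$$
\cA=D_G\quad (F=\R),\qquad \cA=D_G\otimes\ol D_G\quad (F=\CC).
$$
This algebra acts on half-densities and is closed under formal adjoints $a\mapsto a^\dagger$.

Boundary conditions for $\cA$ come from the unstable bundles. Let $\cD$ be the space of generalized half-densities on the whole stack $\Bun(F)$ (Section \ref{stack}). For a character $\chi$ of $\cA$, let $\cD^\chi\subset\cD$ be the eigenspace. We will see that $\cH\subset\cD$, and we set
$$
\cS=\{u\in\cH\mid au\in\cH\text{ for all }a\in\cA\},
$$
where $au$ is computed in $\cD$.

Let $X^\circ=X(\CC)$ if $F=\CC$, and $X^\circ=X(\CC)\setminus X(\R)$ if $F=\R$. For $x\in X^\circ$ and a dominant coweight $\la$ of $G$ there is a Hecke operator $H_\la(x)$ on $\cD$ (Section \ref{hecke}).

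\begin{theorem}\label{spectral}\hfill
\begin{enumerate}
\item We have $\cH\subset\cD$. The operators $H_\la(x)$, $\la\ne0$, restrict to commuting compact normal operators on $\cH$ with zero common kernel.
\item The space $\cS$ contains $C_c^\infty(M)$. Every $a=a^\dagger\in\cA$ is essentially self-adjoint on $\cS$, and $\cA$ acts by scalars on each joint eigenspace of the Hecke operators.
\item The joint spectrum of $\cA$ is a closed discrete subset of $\on{Spec}\cA$. For every $\chi$, the space $\cD^\chi$ is finite-dimensional and lies in $\cH$.
\end{enumerate}
\end{theorem}

\subsection{The main theorem}\label{mainsec}

Now let $F=\R$ and $X(\R)=\emptyset$. Put $\Gamma=\pi_1(X(\CC)/\tau)$ and $\Gamma_0=\pi_1(X(\CC))$, a subgroup of index two. Uniformization realizes $\Gamma$ as a torsion-free discrete subgroup of $PGL_2(\R)\subset PSL_2(\CC)$. Such a group lifts to $SL_2(\CC)$ \cite{Cu}, and we fix a lift. Its restriction to $\Gamma_0$ is a theta characteristic, so each oper $\chi$ on $X(\CC)$ has a monodromy $\rho_\chi:\Gamma_0\to G^\vee$.

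Let $\Z/2$ act on $G^\vee$ by $\iota=\theta\circ *$. A \emph{descent} of $\chi$ is a homomorphism
$$
\rho:\Gamma\to G^\vee\rtimes\Z/2
$$
which extends $\rho_\chi$ and is non-trivial modulo $G^\vee$.

\begin{theorem}\label{main}
Let $X$ be a real curve without real points. The joint eigenspaces of the Hecke operators in $\cH$ are one-dimensional, and they are in bijection with the pairs $(\chi,\rho)$, where $\chi$ is an oper and $\rho$ is a descent of $\chi$. On the line attached to $(\chi,\rho)$, the algebra $D_G$ acts by $\chi$ and the Hecke operators act by formula \eqref{beta}.

In particular, $\chi$ is in the spectrum of $D_G$ if and only if it has a descent. Its multiplicity is then $|(Z^\vee)^\theta|$.
\end{theorem}

We deduce this from the next two results. Write $\cH_\R$ and $\cH_\CC$ for the Hilbert spaces of $X$ and of $X_\CC$.

\begin{theorem}[Base change]\label{bc}
Let $X(\R)=\emptyset$. The Hecke spectrum of $\cH_\R$ is simple. It consists of those joint eigenvalues $\beta=(\beta_\la(x))$ on $\cH_\CC$ that satisfy $\beta_{\theta\la}(\tau x)=\beta_\la(x)$.
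\end{theorem}

\begin{theorem}\label{complex}
Let $F=\CC$, and fix a theta characteristic. The Hecke spectrum of $\cH$ is simple. The spectrum of $\cA$ consists of the pairs $(\chi,\ol\chi^*)$ with $\rho_\chi\simeq\ol\rho_\chi$, each with multiplicity $|Z^\vee|$.
\end{theorem}

\subsection{Earlier work}

The prediction of \cite{GW} is verified for $GL_1$ in \cite[Sect.~4]{EFK4}. Part (1) of Theorem \ref{spectral} is the Compactness Conjecture of \cite{EFK2,EFK4} at points with residue field $\CC$. For $PGL_2$ over local fields, compactness was proved in genus zero in \cite{EFK3} and in any genus by Polishchuk \cite{P}. Theorem \ref{complex} and the formula for the Hecke eigenvalues were conjectured in \cite{EFK1,EFK2}. Discreteness of the set of real opers is due to Faltings \cite{Fa1} for $SL_2$ and to Dimakis and Wentworth \cite{DW} for $SL_n$.

Several of our tools are borrowed. Half-densities on the whole stack are the point of view of \cite{BK2}. Section \ref{stack} is an analytic form of the contraction argument of Drinfeld and Gaitsgory \cite{DG}. As in \cite{EFK3,P}, compactness comes from the dominance of a high power of a Hecke correspondence. Base change by a twisted trace formula is the method of Saito, Shintani and Langlands \cite{La}. The moduli space on its geometric side appears, over finite fields, in the work of Frenkel and Ng\^o \cite{FN}. We also use the geometric Langlands correspondence \cite{GR}.

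\subsection{The structure of the paper}

Part I treats both fields at once. In Sections \ref{stack} and \ref{hecke} we show that powers of Hecke operators are smoothing on certain Sobolev spaces on the stack. In Section \ref{opers} we relate Hecke operators to opers. Section \ref{spec} contains the proofs of Theorems \ref{spectral} and \ref{complex}. Part II proves the trace identity and Theorems \ref{bc} and \ref{main}.

\part*{Part I}

\section{Half-densities on the stack}\label{stack}

\subsection{Charts}

A \emph{chart} is a smooth morphism $U\to\Bun$ from a smooth $F$-variety. Every $F$-point lifts to some chart, since $\Bun$ is locally a quotient by $GL_n$. An element of $\cD$ is a collection of generalized sections of the pull-backs of $|K|^{1/2}$ to the manifolds $U(F)$, compatible with smooth maps of charts. Here $|K|$ is formed with the normalized absolute value of $F$. A measurable half-density on $M$ pulls back to a section defined almost everywhere on each chart. It belongs to $\cD$ if these sections are locally integrable.

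A \emph{cut-off} is a non-negative function in some $C_c^\infty(U(F))$. We write $\|\cdot\|_{r,p}$ for the norm of the Sobolev space $W^{r,p}$. Pull-back by a surjective submersion preserves local Sobolev norms up to equivalence. So a local estimate near a bundle may be checked in any one chart.

Inner forms of $G$ have the same stack, so we assume that $G$ is quasi-split. A bundle $E$ has a Harder--Narasimhan type $\nu$, which is a dominant rational coweight. Its canonical reduction is defined over $F$. Hence $E$ specializes over $F$ to a bundle $\on{gr}E$ induced from a semistable bundle for a Levi subgroup $L$. Call $E$ \emph{moderate} if $\langle\alpha,\nu\rangle\le2g_X-2$ for all simple roots $\alpha$.

\begin{lemma}
There is a cut-off $\zeta$ on a chart $U_0$ such that every moderate $E\in\Bun(F)$ lifts to a point where $\zeta>0$.
\end{lemma}

\begin{proof}
Only finitely many types occur. The stack of semistable $L$-bundles of a given degree is $[R/GL_n]$, where $R$ has a projective good quotient \cite{Ram}. Over an affine open subset of the quotient, embed $R$ equivariantly into a representation. The closure of each $GL_n(F)$-orbit contains a minimal vector \cite{RS}, and the set of minimal vectors is proper over the quotient. So a compact subset of $R(F)$ meets all orbit closures. Choose $\zeta$ so that the image of $\{\zeta>0\}$ in $\Bun(F)$ contains the images of these compact sets. This image is open, so it contains every bundle that specializes into it.
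\end{proof}

\subsection{Very unstable bundles}

\begin{proposition}\label{control}
For every cut-off $\zeta'$ there is $p_0>1$ such that, for $1<p\le p_0$ and $r\le0$,
$$
\|\zeta'u\|_{r,p}\le C\|\zeta u\|_{r,p},\qquad u\in\cD.
$$
For $r=0$ the same holds for all measurable half-densities $u$ on $M$.
\end{proposition}

\begin{proof}
It suffices to prove the estimate near each $E\in\Bun(F)$. It holds near moderate bundles, and we use induction on the type $\nu$. Let $E$ be non-moderate. Since $E$ specializes to $\on{gr}E$, we may assume $E=\on{gr}E$.

Let $\eta$ be minus the sum of the fundamental coweights $\omega_i$ with $\langle\alpha_i,\nu\rangle>2g_X-2$. It is defined over $F$ and central in $L$, so it gives a grading $\ad E=\bigoplus\g_j$. For $j<0$ the bundle $\g_j$ is a sum of semistable bundles of slope greater than $2g_X-2$. Therefore
$$
H^1(\ad E)=H^1(\g_0)\oplus W,\qquad W=\bigoplus_{j>0}H^1(\g_j).
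$$
Take an $\eta$-invariant slice in a local presentation of $\Bun$ as a quotient. This is a chart with local analytic coordinates $(m,v)\in H^1(\g_0)\times W$, in which $\eta(t)$, $0<t\le1$, acts linearly by $(m,v)\mapsto(m,t\cdot v)$.

The tangent space to the Harder--Narasimhan stratum of $E$ meets $W$ in zero. The stratum is invariant under the contraction, so it meets $0\times W$ only at the origin. Thus the points $(0,v)$, $v\ne0$, have strictly smaller type. By induction, the estimate holds near $0\times\mathsf A$ for a compact annulus $\mathsf A\subset W\setminus0$.

The weight of $\eta$ on $K_E=\det R\Gamma(\ad E)$ is $\sum_j j\chi(\g_j)=-2\mathsf a$, where $\mathsf a=-\sum_{j>0}j\deg\g_j$. By Riemann--Roch, its weight on $\det W$ is
\begin{equation}\label{weights}
\mathsf w=\sum_{j>0}jh^1(\g_j)\ge\mathsf a+(g_X-1)\sum_{j>0}j\on{rk}\g_j>\mathsf a.
\end{equation}
If $F=\CC$, double both $\mathsf a$ and $\mathsf w$. In an equivariant trivialization of $K$ we have $u(m,t\cdot v)=t^{-\mathsf a}u(m,v)$.

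Put $t_k=2^{-k}$. Choose $\vartheta$ supported in an annulus so that $\sum_{k\ge0}\vartheta(t_k^{-1}\cdot v)=1$ for small $v\neq0$, and let $u_k=\vartheta(t_k^{-1}\cdot v)u$. For a test function $f$,
$$
\langle u_k,f\rangle=t_k^{\mathsf w-\mathsf a}\langle\vartheta u,f(m,t_k\cdot v)\rangle,\qquad
\|f(m,t_k\cdot v)\|_{-r,p'}\le Ct_k^{-\mathsf w/p'}\|f\|_{-r,p'},
$$
where $1/p+1/p'=1$ and we used $-r\ge0$. If $p$ is close to $1$, then $\mathsf w-\mathsf a-\mathsf w/p'>0$. So $u'=\sum u_k$ converges in $W^{r,p}$ and satisfies the estimate.

Near the origin, $u-u'$ is supported on $v=0$ and is homogeneous of degree $-\mathsf a$. Distributions supported on $v=0$ have degrees at most $-\mathsf w$. So $u=u'$ by \eqref{weights}. For measurable $u$ this last step is unnecessary.
\end{proof}

For $p>1$ and $r\le0$, put
$$
B^r=B^{r,p}=\{u\in\cD\mid\|\zeta u\|_{r,p}<\infty\}.
$$
By Proposition \ref{control}, these are Banach spaces continuously embedded in $\cD$. Their union is $\cD$. The space $B^0$ consists of all measurable half-densities on $M$ with $\|\zeta u\|_{0,p}<\infty$, and these are locally integrable on every chart.

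\section{Hecke operators}\label{hecke}

\subsection{Definition}\label{def}

By a \emph{correspondence} we mean a pair of smooth morphisms $q_1,q_2:Y\to\Bun$ with an isomorphism
$$
\kappa:q_1^*K\otimes q_2^*K\simeq K_Y^{\otimes2},
$$
given up to sign. It defines an operator $q_{2*}q_1^*$ on half-densities, with bilinear form $\int_{Y(F)}q_1^*u\cdot q_2^*v$.

Let $t$ be a coordinate at $x\in X^\circ$. Let $Y_\la(x)$ be the stack of modifications $E\dashrightarrow E'$ of type exactly $\la$ at $x$. For $F=\R$, the conjugate modification is made at $\tau x$. In both cases the $F$-points of a fiber of $q_1$ form $\Gr_\la(\CC)$. Put $n_\la=\dim\Gr_\la$.

Let $A=\ad E$ and $A'=\ad E'$, viewed as lattices in the same generic fiber. Then $K_Y=\det R\Gamma(A\cap A')$. The relative tangent spaces of $q_1,q_2$ are $A/(A\cap A')$ and $A'/(A\cap A')$. They are dual under $\on{Res}(\cdot,\cdot)dt$, where $(\cdot,\cdot)$ is the Killing form. This gives $\kappa$, and the resulting operator is $H_\la(x)$. It is multiplied by $|a|^{n_\la}$ if $t$ is replaced by $at$. At $\tau x$ we always use the coordinate conjugate to the one at $x$.

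Schubert varieties are Gorenstein with rational singularities \cite{Fa2,BK1}. Hence the measure defining $H_\la(x)$ extends to a smooth density on an equivariant resolution of $\ol\Gr_\la$. This resolution gives a stack $\wt Y_\la(x)$, smooth and proper over $\Bun$ by both projections. So $H_\la(x)$ acts on $\cD$. The Hecke operators commute, and \cite{BK1,EFK2}
\begin{equation}\label{mult}
H_\la(x)H_\mu(x)=H_{\la+\mu}(x),\qquad H_\la(x)^\dagger=H_{\la^*}(x).
\end{equation}
We write $\omega=\sum\omega_i$ for the sum of the fundamental coweights; thus $\omega^*=\omega$.

\subsection{Dominance}

The cone of $R\Gamma(A\cap A')\to R\Gamma(A)\oplus R\Gamma(A')$ is $R\Gamma(A+A')$. By Serre duality, $(q_1,q_2)$ is smooth at the points where $H^0((A\cap A')\otimes K_X)=0$. Similarly, let $y$ be a point away from the modification. If
\begin{equation}\label{free}
H^0\bigl((A\cap A')\otimes K_X(ky)\bigr)=0,
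\end{equation}
then $Y$ is smooth at this point over the stack of pairs of bundles with an isomorphism over the divisor $ky$.

\begin{lemma}\label{dominant}
Fix $\la\ne0$, $k\geq 0$, $y$ and a bounded family of bundles. If $N$ is large, then for each $E$ in the family, \eqref{free} holds for the generic modification of $E$ of type $N\la$ at $x$.
\end{lemma}

\begin{proof}
We may work over $\CC$ and modify only at $x$, since further modifications shrink $A\cap A'$. Trivialize $E$ \'etale locally at $x$. The field $\CC(\!(t)\!)$ has infinite transcendence degree over $\CC(X)$. So there is $g\in G(\CC[[t]])$ which is a generic point of $G$ over $\CC(X)$. For the modification given by $gt^{N\la}$, we have at $x$
$$
A\cap A'\subset\Ad(g)\bigl(\mathfrak p[[t]]+t^N\g[[t]]\bigr),
$$
where $\mathfrak p$ is a proper parabolic subalgebra independent of $N$. The finite-dimensional spaces in \eqref{free} decrease with $N$, and an element $\phi$ of their intersection takes values in $\Ad(g)\mathfrak p$. By genericity of $g$, all conjugates of $\phi$ lie in $\mathfrak p$. As $\g$ is simple, $\phi=0$. So \eqref{free} holds for large $N$. The condition is open in $(E,g)$ and persists as $N$ grows, so $N$ may be chosen uniformly.
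\end{proof}

\subsection{Smoothing}

The following argument is modeled on \cite{CNSW}.

\begin{proposition}\label{smooth}
Let $H=H_\la(x)$, $\la\neq0$, and let $p>1$ be close enough to $1$. Then $H$ is bounded on $B^r$ for all $r\le0$, and there are $N$ and $\epsilon>0$ such that
$$
\|\zeta H^Nu\|_{r+\epsilon,p}\le C_r\|\zeta u\|_{r,p},\qquad r\le0.
$$
Hence $H^N$ is compact on $B^r$, and every generalized eigenvector of $H$ in $\cD$ with non-zero eigenvalue lies in $B^0$.
\end{proposition}

\begin{proof}
By properness, $\zeta H_\mu(x)$ is a finite sum of operators $Ru=q_{2*}(e\cdot q_1^*u)$. Here $q_1,q_2$ are the real-analytic submersions from $(U\times_{\Bun}\wt Y_\mu(x)\times_{\Bun}U_0)(F)$ to $U(F)$ and $U_0(F)$, and $e$ is smooth with compact support in a coordinate patch. Such an $R$ is bounded on $L^1$, on $L^\infty$, and on $W^{r,p}$ for all real $r$. Together with Proposition \ref{control}, this proves boundedness.

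Now take $\mu=N\la$ with $N$ large. Let $\mathcal J$ be the sum of the squares of the maximal minors of $d(q_1,q_2)$. By Lemma \ref{dominant}, $\mathcal J$ does not vanish identically on the fiber of $q_2$ near any point of $\supp e$. So, locally on $\supp e$, some derivative of $\mathcal J$ along the fibers is bounded away from zero. By van der Corput's sublevel estimate, the set $\{\mathcal J\le2h\}\cap\supp e$ has measure $O(h^{c})$ in each fiber, uniformly, for some $c>0$.

Split $R=R'+R''$ by a smooth function of $\mathcal J/h$, with $R'$ supported where $\mathcal J\le2h$ and $R''$ where $\mathcal J\ge h$. The norm of $R'$ is $O(h^{c})$ on $L^\infty$ and $O(1)$ on $L^1$, hence $O(h^{c/p'})$ on $L^p$. Where $\mathcal J\ge h$, vector fields on $U_0(F)$ lift to vector fields killed by $dq_1$, with $C^1$ norms bounded by a power of $h^{-1}$. So $R'':L^p\to W^{1,p}$ has norm $O(h^{-C})$.

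Since $h$ is arbitrary, $R$ maps $L^p$ to $W^{2\epsilon,p}$ for some $\epsilon>0$. Interpolating with the boundedness on $W^{2r,p}$, we get $R:W^{r,p}\to W^{r+\epsilon,p}$. The last assertions follow from Rellich's theorem and iteration.
\end{proof}

\section{Hecke operators and opers}\label{opers}

\subsection{Oper curves}

Let $B^\vee=T^\vee N^\vee$ be the Borel subgroup of the pinning, $\mathfrak b$ its Lie algebra, and $\mathsf f$ the sum of the negative simple root vectors. A point $s$ of $\cN=G^\vee/N^\vee$ is a collection of non-zero vectors $s_\la\in V_\la$ satisfying the Pl\"ucker relations. Let $\dot w_0$ be the Weyl element of the principal $SL_2$. For $s,s'\in\cN$ put
$$
[s,s']_\la=\langle s_\la,s'_{\la^*}\rangle,
$$
with the invariant pairing normalized by $[N^\vee,\dot w_0N^\vee]_\la=1$. The element $\dot w_0$ is fixed by pinned automorphisms, and $\dot w_0^2$ acts on $V_\la$ by $(-1)^{n_\la}$. Hence
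\begin{equation}\label{sym}
[s',s]_\la=(-1)^{n_\la}[s,s']_{\la^*},\qquad[\iota s,\iota s']_\la=[s,s']_{\iota\la}.
\end{equation}

An \emph{oper curve} is a holomorphic map $s=gN^\vee$ from an open subset of $\CC$ to $\cN$ such that $g^{-1}g'\in\mathsf f+\mathfrak b$. Opers on a disc are oper curves modulo $G^\vee$. Parts (1) and (2) below are standard facts about Miura opers \cite{Fr}.

\begin{lemma}\label{miura}
Let $s,s'$ be oper curves on discs, $\ell\in\cN$ and $c\in T^\vee$.
\begin{enumerate}
\item None of the functions $[s(z),\ell]_\la$ vanishes identically.
\item These functions determine $(s,\ell)$ up to a unique element of $G^\vee$. They determine the oper also when it has coefficients in a finite-dimensional commutative algebra, provided they are invertible.
\item The functions $\la(c)[s(z),s'(w)]_\la$ determine $c$ modulo $Z^\vee$. For fixed $c$, they determine $(s,s')$ up to a unique element of $G^\vee$.
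\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near a generic $z$, the flag of $s(z)$ stays in one orbit of the Borel subgroup fixing the flag of $\ell$. Translate $s(z)$ to $N^\vee$, and let $\mathfrak b'$ be the Lie algebra of this subgroup. Then $\mathsf f\in\mathfrak b+\mathfrak b'$. This space is stable under a common maximal torus, so $\mathfrak b'$ contains all its negative simple root spaces. Thus the two flags are opposite.

(2) Take $\ell=\dot w_0N^\vee$. By (1), generically $s=ntN^\vee$, with $n$ in the opposite unipotent group and $t\in T^\vee$. Here $\la(t)=[s,\ell]_\la$, and $g=nt$ satisfies $g^{-1}g'=\mathsf f+t^{-1}t'$. This determines $g$ up to the stabilizer of $\ell$. The stabilizer of two opposite points of $\cN$ is trivial.

(3) Apply (2) for each fixed $w$. The resulting element of $G^\vee$ does not depend on $w$, because $s$ has trivial stabilizer by (1). It remains to note that right translation by an element of $T^\vee$ takes an oper curve to an oper curve only if the element is central.
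\end{proof}

\subsection{A larger Hecke algebra}

We need two known results. Let $\mathfrak z$ be the center of the affine vertex algebra at the critical level, and $\mathcal L$ the critical line bundle on the affine Grassmannian $\Gr$. For $V\in\on{Rep}G^\vee$, let $\IC_V$ be the corresponding right $D$-module on $\Gr$, and $\cV_V=\Gamma(\Gr,\IC_V\otimes\mathcal L)^{G[[t]]}$.

\smallskip
(BD) \cite[Sects.~5.2, 5.4, 8.1]{BD}; see also \cite{Ras}. Convolution gives isomorphisms $\cV_V\otimes_{\mathfrak z}\cV_{V'}\simeq\cV_{V\otimes V'}$. The tensor functor $V\mapsto\cV_V$, with its action of $\on{Der}\CC[[t]]$, is the universal oper on the formal disc. The translation operator $\nabla$ is the oper connection. The lowest $L_0$-degree in $\cV_\la$ is $-n_\la/2$, and the part of this degree is spanned by the Pl\"ucker vector $s_\la$ of the oper.

\smallskip
(K) \cite{Ka}; see also \cite[Ch.~12]{SS}. For regular holonomic $D$-modules $\mathcal M_1,\mathcal M_2$, sesquilinear pairings with values in distributions correspond to morphisms $\ol{DR(\mathcal M_2)}\to\mathbb D\,DR(\mathcal M_1)$. This is compatible with proper direct images, which act on distributions by integration.

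\smallskip
By (K), each $\IC_\la$ has a perfect pairing with itself, unique up to a scalar, and it has no non-zero pairing with $\IC_\mu$ for $\mu\ne\la$. So $v,v'\in\cV_\la$ give a compactly supported $G[[t]]$-invariant distribution on $\Gr$ with values in $\mathcal L\otimes\ol{\mathcal L}$. Applying it to the modifications at $x$ gives an operator $H_x(v,v')$ on $\cD$. Use a coordinate $z$ on a disc in $X^\circ$, and $t=z-x$. These operators have the following properties.

\smallskip
(a) \emph{The pairings can be normalized so that $H_x(s_\la,s_\la)=H_\la(x)$.} The measure defining $H_\la(x)$ is the squared modulus of an invariant $\mathcal L$-valued top form on a resolution of $\ol\Gr_\la$. This form gives an invariant section, of degree $-n_\la/2$, of the direct image $D$-module. The latter is the sum of $\IC_\la$ and of modules $\IC_\mu$ with $\mu<\la$. By (BD) the section is a multiple of $s_\la$, and by (K) its pairing with itself is the given measure.

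(b) \emph{$H_x(v,v')$ is $\mathfrak z$-linear in $v$ and $\mathfrak z$-antilinear in $v'$.} Here $\mathfrak z$ acts on $\cD$ through the map $\mathfrak z\to\cA$ attached to $x$. Indeed, convolution commutes with the action of the affine Lie algebra on bundles trivialized on the formal disc at $x$, and this action defines the map $\mathfrak z\to\cA$.

(c) \emph{$\partial_xH_x(v,v')=H_x(\nabla v,v')$ and $\ol\partial_xH_x(v,v')=H_x(v,\nabla v')$.} Indeed, the construction is equivariant under $\on{Der}\CC[[t]]$.

(d) \emph{$H_x(v_1,v_1')H_x(v_2,v_2')=H_x(v_1\otimes v_2,v_1'\otimes v_2')$}, where $\IC_{V_\la\otimes V_\mu}$ carries the direct image of the product pairing. By (K), this pairing is perfect and makes different isotypic components orthogonal.

\smallskip
Operators at distinct points commute, and by continuity so do operators at the same point. So the $H_x(v,v')$ with fixed $x$ generate a commutative algebra $\mathcal R_x$ of countable dimension. It contains $\cA$ and all derivatives of $H_\la(z)$ at $z=x$.

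A character of $\cA$ gives two opers $\chi_1,\chi_2$ on our disc. The first is its restriction to $\mathfrak z$. The second is the conjugate of its restriction to $\ol{\mathfrak z}$. Transposition of differential operators acts on opers by $*$ \cite[Sects.~3.4, 8.1]{EFK1}. Hence the character satisfies $\chi(a^\dagger)=\ol{\chi(a)}$ for all $a$ if and only if $\chi_2=\chi_1^*$.

\subsection{Eigenvalues}

\begin{proposition}\label{char}
There is $c\in T^\vee$, depending only on $G_\CC$, with the following property. Every character of $\mathcal R_x$ maps the Taylor series of $H_\la(z)$ at $x$ to that of
\begin{equation}\label{local}
\la(c)[s(z),s'(\ol z)]_\la,
\end{equation}
where $s$ and $s'$ are oper curves for $\chi_1$ and $\ol\chi_2^*$, independent of $\la$.
\end{proposition}

\begin{proof}
Identify the fibers of the two opers at $x$ with the standard fiber functor. By (b), the character gives sesquilinear forms $h_\la$ on $V_\la$. By (d), the restriction of $h_\la\otimes h_\mu$ to a summand $V_\nu$ of multiplicity one is a universal non-zero multiple of $h_\nu$, and this summand is orthogonal to the others.

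Taking $\mu=\la^*$ and $\nu=0$, we see that $h_\la$ is non-degenerate. For $\nu=\la+\mu$ the multiple is $1$, by (a) and \eqref{mult}. Let $v\mapsto\ol v^*$ be the antilinear map $V_\la\to V_{\la^*}$ given by the pinning, and write $h_\la(v,v')=\langle v,g_\la\ol{v'}^{*}\rangle$. The invertible maps $g_\la$ respect Cartan products. So they define an automorphism of the flag variety which acts trivially on its Picard group. Such an automorphism is inner. Thus $g_\la=\la(c)g$ with $g\in G^\vee$ and $c\in T^\vee$.

For a simple root $\alpha_i^\vee$ of $G^\vee$, the summand $V_{2\omega_i-\alpha^\vee_i}\subset V_{\omega_i}^{\otimes2}$ has multiplicity one. It shows that $\alpha_i^\vee(c)$ is a universal constant. So $c$ is universal modulo $Z^\vee$, and a central factor can be absorbed in $g$. Finally, $\sum_n(z-x)^n\nabla^ns_\la/n!$ is the Taylor series of the oper curve. So (a) and (c) give \eqref{local}.
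\end{proof}

\begin{corollary}\label{eigen}\hfill
\begin{enumerate}
\item The operators $H_\omega(z)$, with $z$ in a disc, have zero common kernel in $\cD$.
\item If a joint eigenspace of the Hecke operators in $\cD$ is non-zero and finite-dimensional, then its eigenvalues $\beta_\la(z)$ are locally given by \eqref{local}, and $\cA$ acts on it by scalars.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The common kernel is an $\mathcal R_x$-module. If it is non-zero, the image of $\mathcal R_x$ in its endomorphisms has a character, because its dimension is countable. This character kills the Taylor series of $H_\omega$, contrary to Lemma \ref{miura}(1).

(2) The eigenspace is an $\mathcal R_x$-module. The functions $\beta_\la$ are real-analytic by (b) and (c), so Proposition \ref{char} gives the formula. Choose $x$ with all $\beta_\la(x)\ne0$, and let $\mathcal R$ be the image of $\mathcal R_x$ in the endomorphisms of the eigenspace. By (d), the functionals $H_x(\cdot,s_\la)$ satisfy the Pl\"ucker relations. They form an $\mathcal R$-point $\ell$ of $\cN$. Its pairings with the $\mathcal R$-valued oper curve are the holomorphic Taylor series of the $H_\la$, which are scalar. By Lemma \ref{miura}(2), $\mathfrak z$ acts by scalars. The same holds for $\ol{\mathfrak z}$, and these two algebras generate $\cA$.
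\end{proof}

\section{The spectral decomposition}\label{spec}

\subsection{Eigendistributions}

Let $\Delta_\chi$ be the $D$-module on $\Bun_\CC$ given by the quantum Hitchin system with eigenvalue $\chi$. We use the following facts.
\begin{itemize}
\item $\Delta_\chi$ is a Hecke eigensheaf for $\rho_\chi$, and it is generically a non-zero connection. The representation $\rho_\chi$ is irreducible, with centralizer $Z^\vee$ \cite{BD}.
\item $\Delta_\chi$ is regular holonomic \cite{AGKRRV} and irreducible on each of the $|Z^\vee|$ connected components \cite{FR}. Its dual is $\Delta_{\chi^*}$ \cite[Sect.~8.2]{EFK1}.
\item A Hecke eigensheaf with a given irreducible eigenvalue is unique up to tensoring with a complex of vector spaces \cite{GR}.
\end{itemize}

\begin{lemma}\label{exist}
Let $F=\CC$. For any character $\chi=(\chi_1,\ol\chi_2)$ of $\cA$ we have $\dim\cD^\chi\le|Z^\vee|$. If $\chi_1$ and $\ol\chi_2^*$ have isomorphic monodromies, then equality holds, and each component of $\Bun$ carries a non-zero element of $\cD^\chi$.
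\end{lemma}

\begin{proof}
By (K), $\cD^\chi=\on{Hom}(\ol{DR(\Delta_{\chi_2})},DR(\Delta_{\chi_1^*}))$. Both perverse sheaves are irreducible on each component. They are Hecke eigensheaves for $\ol\rho_{\chi_2}$ and $\rho_{\chi_1^*}$, so they are isomorphic when these representations are.
\end{proof}

\begin{lemma}\label{integrable}
For either $F$, the space $\cD^\chi$ is finite-dimensional. It is spanned by generalized eigenvectors of operators $H_\omega(x)$ with non-zero eigenvalues. Its elements are locally integrable on all charts.
\end{lemma}

\begin{proof}
An element of $\cD^\chi$ supported on a proper subvariety generates, locally, a torsion quotient of $\Delta_{\chi_1}$. So it is zero. Hence $\cD^\chi$ embeds into the horizontal sections of a connection of finite rank on a manifold with finitely many components. This proves finiteness. Decompose $\cD^\chi$ under the Hecke operators, and apply Corollary \ref{eigen}(1) and Proposition \ref{smooth}.
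\end{proof}

\begin{lemma}\label{nonzero}
For either $F$ and $p$ close to $1$, the space $B^0$ contains a half-density which is positive almost everywhere.
\end{lemma}

\begin{proof}
Let $\varsigma$ be a generically non-zero rational section of $K$. Choose a proper birational $F$-morphism $\wt U\to U_0$, with $\wt U$ smooth, on which the rational map to a compactification of $\Bun^\circ$ is regular. Choose it so that the divisors of $\varsigma$ and of the Jacobian together have normal crossings. For a component $P$ of their union, let $m_P$ and $k_P$ be the two multiplicities.

The Fuchsian oper on $X_\CC$ has real monodromy and is fixed by $*$. By Lemmas \ref{exist} and \ref{integrable}, there is a locally integrable half-density on $\Bun(\CC)$ which is real-analytic and non-zero on a dense open set. Suppose that $P$ dominates a component of $\Bun^\circ$. Integrability near a general complex point of $P$ gives $m_P/2+k_P>-1$. Then $pm_P/2+k_P>-1$ for $p$ close to $1$.

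Remove from $\Bun^\circ$ the closures of the images of the other components $P$. If $C$ is a compact set of $F$-points of what remains, these inequalities show that $1_C|\varsigma|^{1/2}\in B^0$. Take a convergent sum of such half-densities.
\end{proof}

\subsection{The Hilbert space}

\begin{proposition}\label{hilb}
We have a continuous inclusion $\cH\subset\cD$, and the $H_\la(x)$, $\la\ne0$, are compact on $\cH$. Let $Q=H_\mu(x)$ with $\mu=\mu^*\neq0$, and let $\xi\ne0$. Then the kernel of $Q-\xi$ on $\cD$ is a finite-dimensional subspace of $\cH$, and
\begin{equation}\label{fitting}
\cD=\ker(Q-\xi)\oplus(Q-\xi)\cD.
\end{equation}
Moreover, some power of $Q$ is of trace class on $\cH$.
\end{proposition}

\begin{proof}
Take $p$ close to $1$. By Lemma \ref{nonzero}, $B^0$ is an $L^p$-space on $M$ with a weight that is positive and finite almost everywhere. Identify its dual with a space $B'$ of half-densities by the pairing $\int_Muv$. The Banach space $\mathcal E=B^0\cap B'$ embeds continuously and densely in both $B^0$ and $\cH$.

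The operator $Q$ has a positive symmetric kernel, so it acts on $B'$ as the transpose of its action on $B^0$. By Proposition \ref{smooth}, a power of $Q$ is compact on $B^0$ and on $B'$, hence on $\mathcal E$. The Riesz projections at $\xi$ on $\mathcal E$ and on $B^0$ are compatible and have finite rank. By density they have the same range. On this range $Q$ is symmetric, hence scalar. By Proposition \ref{smooth}, this range is also the generalized eigenspace in each $B^r$. This proves \eqref{fitting}.

We now use the argument of Krein and Lax \cite{Lax}. For $f\in\mathcal E$ with $\|f\|_{\cH}=1$, the Cauchy--Schwarz inequality gives $\|Qf\|_{\cH}^{2^n}\le\|Q^{2^n}f\|_{\cH}$. So the norm of $Q$ on $\cH$ is at most its spectral radius on $\mathcal E$. Apply this after removing the finitely many eigenspaces with $|\xi|>\epsilon$. We find that $Q$ is compact on $\cH$, with the same non-zero eigenvalues as on $\mathcal E$. By \eqref{mult}, $H_\la(x)^\dagger H_\la(x)=H_{\la+\la^*}(x)$, so $H_\la(x)$ is compact too.

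Let $E\in\Bun(F)$. By Lemma \ref{dominant}, for large $N$ there is an $F$-point of $Y_{N\mu}(x)$ joining $E$ to a point of $M$, at which $(q_1,q_2)$ is smooth. So there is a neighborhood $O$ of a lift of $E$ to a chart such that $Q^N|u|\ge C^{-1}\int_O|u|$ on a fixed open subset of $M$. Hence $\int_O|u|\le C'\|u\|_{\cH}$. This proves $\cH\subset\cD$.

Finally, let $\mathcal W^r=\{u\in\cD\mid\zeta u\in W^{r,2}\}$, a Hilbert space for $r\le0$. We have $\mathcal W^r\subset B^r$, and $B^0\subset\mathcal W^{r_0}$ for some $r_0$. For $r\ll r_0$ the inclusion $\mathcal W^{r_0}\to\mathcal W^r$ is of trace class. A power $Q^n$ maps $B^r$ to $B^0$, so it is of trace class on $\mathcal W^r$. By Weyl's inequality its eigenvalues are absolutely summable. These are also its eigenvalues on $\cH$, where it is self-adjoint.
\end{proof}

\subsection{Proof of Theorem \ref{spectral}}

Part (1) follows from Proposition \ref{hilb}, \eqref{mult} and Corollary \ref{eigen}(1). So $\cH$ is the orthogonal sum of joint eigenspaces $\cH_\beta$, and for each $\beta$ some $\beta_\omega(x)$ is non-zero. By Proposition \ref{hilb}, $\cH_\beta$ is finite-dimensional and is the full joint eigenspace in $\cD$. By Corollary \ref{eigen}(2), $\cA$ acts on it by a character $\chi_\beta$. We have $\ol\beta_\la=\beta_{\la^*}$. Conjugating \eqref{local} and using Lemma \ref{miura}(2), we obtain $\chi_2=\chi_1^*$. Thus $\chi_\beta(a^\dagger)=\ol{\chi_\beta(a)}$.

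The projection onto $\ker(Q-\xi)$ given by \eqref{fitting} commutes with $\cA$, and it restricts to the orthogonal projection on $\cH$. So if $u=\sum u_\beta\in\cS$, then $au=\sum\chi_\beta(a)u_\beta$. Conversely, if this series converges in $\cH$, its sum is $au$, because $\cH\to\cD$ is continuous. Therefore
$$
\cS=\Bigl\{\sum u_\beta\Bigm|\sum|\chi_\beta(a)|^2\|u_\beta\|^2<\infty\text{ for all }a\in\cA\Bigr\}.
$$
Integration by parts on $M$ shows that $C_c^\infty(M)\subset\cS$. This proves (2).

The statement about $\cD^\chi$ in (3) follows from Lemma \ref{integrable} and Proposition \ref{hilb}. It remains to exclude an infinite sequence of distinct $\beta^{(n)}$ whose characters converge. Given such a sequence, write
$$
\beta^{(n)}_\omega(z)=\omega(c)\langle s^{(n)}_\omega(z),g_ns'^{(n)}_\omega(\ol z)\rangle,
$$
where $g_n\in G^\vee$ and the oper curves converge to $s$ and $s'$. These functions tend to zero pointwise, since $H_\omega(z)$ is compact. In $\on{End}V_\omega$ we have $\|g_n\|\ge1$. Let $g_\infty\ne0$ be a limit point of $g_n/\|g_n\|$. Then $\langle s_\omega(z),g_\infty s'_\omega(w)\rangle=0$ for $w=\ol z$, hence for all $z,w$.

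Both $g_\infty$ and its transpose preserve the closed cone of extremal vectors. So Lemma \ref{miura}(1) gives $g_\infty s'_\omega(w)=0$ for all $w$. Choose an extremal vector whose image under the transpose is non-zero. This image is orthogonal to all $s'_\omega(w)$, which contradicts the same lemma.\qed

\subsection{Complex curves}

Uniformize $X(\CC)$ by the upper half-plane $\mathbb H$, and lift $\Gamma_0=\pi_1(X(\CC))$ to $SL_2(\R)$ using the theta characteristic. For $\gamma\in SL_2(\CC)$, let $j(\gamma,w)$ be the usual automorphy factor, so that $\gamma'(w)=j(\gamma,w)^{-2}$. If $s$ is an oper curve, so is $w\mapsto(j(\gamma,w)^{n_\la}s_\la(\gamma w))_\la$.

\begin{definition}
A \emph{$\Gamma_0$-parameter} is an oper curve $s:\CC\setminus\R\to\cN$ together with a homomorphism $\rho:\Gamma_0\to G^\vee$ such that
\begin{equation}\label{equiv}
j(\gamma,w)^{n_\la}s_\la(\gamma w)=(\rho(\gamma)s(w))_\la,
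\end{equation}
taken up to the action of $G^\vee$. We attach to it the functions
\begin{equation}\label{beta}
\beta_\la(z)=\la(c)\,[s(z),s(\ol z)]_\la,\qquad z\in\mathbb H.
\end{equation}
\end{definition}

So a $\Gamma_0$-parameter consists of an oper on $X$, an oper on $\ol X$, and an isomorphism of their monodromies. By Lemma \ref{miura}(3), it is determined by $\beta$.

\begin{proposition}\label{cparam}
For $F=\CC$, the spaces $\cH_\beta$ are lines, and \eqref{beta} is a bijection from the set of $\Gamma_0$-parameters to the Hecke spectrum.
\end{proposition}

\begin{proof}
By Corollary \ref{eigen}(2) and analytic continuation, every eigenvalue has the form \eqref{beta} for an oper curve $s$ on $\CC\setminus\R$. It satisfies $\beta_\la(\gamma z)=|\gamma'(z)|^{n_\la}\beta_\la(z)$ for $\gamma\in\Gamma_0$. So Lemma \ref{miura}(3) gives $\rho$ satisfying \eqref{equiv}.

Now fix two opers with isomorphic monodromies, and let $\chi$ be the corresponding character of $\cA$. They underlie exactly $|Z^\vee|$ parameters. By Lemma \ref{exist} and Theorem \ref{spectral}, $\cD^\chi$ is a subspace of $\cH$ of dimension $|Z^\vee|$. An element $e\in Z^\vee$ is a character of $\pi_0(\Bun)$. Multiplication by it preserves $\cD^\chi$ and multiplies $\beta_\la$ by $\la(e)^{\pm1}$. So $\cD^\chi$ carries $|Z^\vee|$ distinct Hecke eigenvalues. Hence each parameter occurs exactly once.
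\end{proof}

Together with the relation $\chi_2=\chi_1^*$, this proves Theorem \ref{complex}.

\part*{Part II}

In this part we prove base change. In Section \ref{trace} we express the trace of a Hecke operator as the volume of a fixed locus. The ordinary trace over $\R$ and the twisted trace over $\CC$ turn out to be the volumes of two real forms of one complex stack. In Section \ref{compare} we construct a volume-preserving bijection between them. Section \ref{proofs} draws the spectral conclusions.

\section{The trace formula}\label{trace}

Let $Y$ be a correspondence and $Z=Y\times_{\Bun\times\Bun}\Bun$ its stack of fixed points. At a point where $Y$ is transversal to the diagonal, $Z$ is smooth and $K_Z=K_Y\otimes K^{-1}$. So $\kappa$ gives a non-vanishing section $\varpi^2$ of $K_Z^{\otimes2}$, and hence a measure $|\varpi|$ on $F$-points. Let $Z^\circ$ be the variety of transversal fixed points over $\Bun^\circ$.

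\begin{lemma}\label{tf}
Let $Y$ be the composition of correspondences $Y_1,Y_2$ which are generically smooth over $\Bun\times\Bun$ and define Hilbert--Schmidt operators on $\cH$. Then the trace of the operator defined by $Y$ is $\vol Z^\circ(F)$. Moreover, for any dense Zariski open substacks $Y_i'\subset Y_i$, almost every point of $Z^\circ(F)$ has its two components in $Y_1'$ and $Y_2'$.
\end{lemma}

\begin{proof}
Shrink $Y_i'$ so that it is smooth over $\Bun^\circ\times\Bun^\circ$. The kernel $k_i\ge0$ of the $i$th operator is the integral over the fibers of $Y_i'(F)$. The trace equals $\iint k_1(m,m')k_2(m',m)$. By Fubini's theorem, this is the volume of the fiber product of $Y_1'(F)$ and $Y_2'(F)$ over $M\times M$, which is an open subset of $Z^\circ(F)$. So it suffices to show that $\vol Z^\circ(F)$ is at most the trace.

Let $\vartheta$ be a cut-off in a coordinate patch of $M$. The coordinates trivialize $K$, so $\kappa$ gives a measure on the part of $Y(F)$ over the patch. Multiply it by $q_1^*\vartheta$ and push it forward by $q_2-q_1$. Near $0$ the result has the density
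$$
\phi(\epsilon)=\iint\vartheta(m)k_1(m,m')k_2(m',m+\epsilon),
$$
which is continuous because $k_i\in L^2$. Now multiply the measure also by a continuous function $0\le f\le1$, compactly supported where $q_2-q_1$ is a submersion. The push-forward has a smaller continuous density. Evaluating at $0$ gives $\int_{Z^\circ(F)}f\vartheta|\varpi|\le\phi(0)$. Let $f$ increase to $1$ and sum over a partition of unity.
\end{proof}

\section{Comparison of traces}\label{compare}

From now on $X$ is a real curve without real points. Let $\sigma$ be the complex conjugation on $\Bun(\CC)$. Pull-back by $\sigma$ is a linear unitary involution of $\cH_\CC$, and
\begin{equation}\label{sigma}
\sigma H_\la(x)\sigma=H_{\theta\la}(\tau x).
\end{equation}

\subsection{Two real forms}

Fix a coordinate disc $\Omega\subset X(\CC)$ disjoint from $\tau\Omega$, and a point $y_0$ outside both discs. For a divisor $\bd=\sum\la_ix_i$ with distinct $x_i\in\Omega$ and dominant $\la_i$, put $H_\bd=\prod H_{\la_i}(x_i)$ and $\tau\bd=\sum\theta\la_i\cdot\tau x_i$.

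\begin{theorem}\label{identity}
For distinct $x_1,x_2\in\Omega$ there is $N$ such that, for all $\bd$ with $\la_1=\la_2=N\omega$,
$$
\Tr(H_\bd\mid\cH_\R)=\Tr(\sigma H_\bd\mid\cH_\CC).
$$
\end{theorem}

Choose $k\ge1$ so that the $k$th congruence subgroup of $G[[t]]$ acts trivially on all $\Gr_{\omega_i}$. Choose $N$ so that, for $i=1,2$, the operators $H_\omega(x_i)^N$ are Hilbert--Schmidt on both spaces, and \eqref{free} holds at $y=y_0$ generically on $Y_{N\omega}(x_i)$. This is possible by Proposition \ref{hilb} and Lemma \ref{dominant}.

Let $Z$ be the fixed stack of the complex correspondence $Y_{\bd+\tau\bd}$. It classifies pairs $(E,\psi)$, where $E$ is a bundle on $X_\CC$ and $\psi:E\dashrightarrow E$ is a modification of type $\bd+\tau\bd$. It has two real forms.

The first is the fixed stack of the real correspondence defining $H_\bd$. Its set $Z_1$ of real points consists of the triples $(E,J,\psi)$, where $J:E\to\sigma E$ is an isomorphism with $\sigma(J)J=1$ and $J\psi=\sigma(\psi)J$.

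The second is the fixed stack of the correspondence defining $\sigma H_\bd$ on the Weil restriction of $\Bun_\CC$. Its set $Z_2$ of real points consists of the pairs $(E,\varphi)$, where $\varphi:E\dashrightarrow\sigma E$ has type $\bd$. Its complexification classifies cycles $E\dashrightarrow E'\dashrightarrow E$ of types $\bd$ and $\tau\bd$. Composition identifies these with the points of $Z$; on $Z_2$ it gives $\psi=\sigma(\varphi)\varphi$.

Both identifications respect transversality and $\pm\varpi^2$, because $\kappa$ is multiplicative for modifications at distinct points. Near a transversal point without automorphisms, $Z_1$ and $Z_2$ are totally real submanifolds of $Z$ of maximal dimension. Their measures are the restrictions of $|\varpi^2|^{1/2}$. Lemma \ref{tf}, whose proof applies equally to the Weil restriction, gives
\begin{equation}\label{vols}
\Tr(H_\bd\mid\cH_\R)=\vol(Z_1\cap Z^\circ),\qquad\Tr(\sigma H_\bd\mid\cH_\CC)=\vol(Z_2\cap Z^\circ).
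\end{equation}

\begin{lemma}\label{jets}
The map $(E,\psi)\mapsto(E,\psi|_{ky_0})$, to the variety of bundles with an automorphism over $ky_0$, is smooth on a dense open subset of $Z^\circ$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{tf} over $\CC$, with $Y_1=Y_{N\omega}(x_1)$ and $Y_2$ the remaining modifications. Let $Y_i'$ be the loci where \eqref{free} holds. The points with components in $Y_1',Y_2'$ are dense in $Z^\circ$. At these points the map is smooth by base change.
\end{proof}

Call $\psi$ \emph{very regular} if, at the generic point of $X$, it is semisimple and the roots take on it distinct values different from $1$. By Lemma \ref{jets} this holds on a dense Zariski open subset of $Z^\circ$. We replace $Z^\circ$ by this subset, which does not change \eqref{vols}. The centralizer of a very regular $\psi$ is a maximal torus $T_\psi$ over $\CC(X)$.

\subsection{Translations}

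Let $\psi$ be very regular. A point $y\notin\supp(\bd+\tau\bd)$ is \emph{good} if $\psi(y)$ is regular semisimple. The finitely many other points are \emph{bad}. At a good point, $T_\psi$ extends to a maximal torus of $\on{Aut}E$ over the formal disc. For a cocharacter $\mu$ of this torus, modify $E$ at $y$ by $\mu(t)$ and keep $\psi$. The result is another point of $Z$, which we call a \emph{translate} of $(E,\psi)$. It has the same automorphism group, since automorphisms lie in the commutative group $T_\psi$.

\begin{lemma}\label{invariance}
Translation by $\mu$ at a fixed point $y$ is a local isomorphism of $Z$. It preserves transversality, and it preserves $\varpi^2$ up to sign.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the stack of modifications $E_1\dashrightarrow E_2$ at $y$ of the type of $\mu$. Let $r_i:\mathcal X\to\Bun_\CC$ be the projections, $A_i=\ad E_i$, and $\cT_i=A_i/(A_1\cap A_2)$ the relative tangent spaces. Modifications at distinct points commute. So $Y_{\bd+\tau\bd}$ lifts to a correspondence $\mathcal Y$ on $\mathcal X$, which is its pull-back under either $r_i$.

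We have $K_{\mathcal X}=\det R\Gamma(A_1\cap A_2)$. The construction of Section \ref{def}, applied to the sheaf $A_1\cap A_2$, gives an isomorphism $\kappa_{\mathcal Y}$. For each $i$ we have $K_{\mathcal X}=r_i^*K\otimes(\det\cT_i)^{-1}$. In these terms $\kappa_{\mathcal Y}$ is, up to sign, the product of $\kappa$ and the identification of the spaces $\cT_i$ at the two ends of $\mathcal Y$.

A translation is a fixed point of $\mathcal Y$. At this point $\psi$ acts on $\cT_i$, and its eigenvalues are values of roots on $\psi(y)$, hence different from $1$. So the fixed stack of $\mathcal Y$ is \'etale over $Z$ by each $r_i$. The point is transversal if and only if its image is, and in that case
$$
\varpi_{\mathcal Y}^2=\pm\frac{\det(\psi\mid\cT_i)}{\det(1-\psi\mid\cT_i)^2}\;r_i^*\varpi^2,\qquad i=1,2.
$$
The spaces $\cT_1$ and $\cT_2$ are dual. The fraction is unchanged when all eigenvalues are inverted. So $r_1^*\varpi^2=\pm r_2^*\varpi^2$.
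\end{proof}

Let $Z'\subset Z$ be the set of points obtained from $Z^\circ$ by finitely many translations. By Lemma \ref{invariance} it is open, and it consists of transversal points without automorphisms. So it is a smooth algebraic space. A translate of a stable bundle need not be stable, but this does not affect volumes:

\begin{lemma}\label{dense}
$Z^\circ$ is dense in $Z'$.
\end{lemma}

\begin{proof}
Let $Z''$ be the union of the connected components of $Z'$ that meet $Z^\circ$. These components are irreducible, so it suffices to show that translations preserve $Z''$. By continuity we may assume that $y_0$ is good. Moving $y$ to $y_0$ through good points moves the translate continuously in $Z'$, so we may assume $y=y_0$. Every cocharacter is a sum of Weyl conjugates of fundamental coweights, so we may assume that $\mu$ is one of these.

Let $\mathcal G$ be the stack of pairs $(E,g)$, with $g$ an automorphism of $E$ over $ky_0$. Consider the triples $(E,E',g)$, where $E'$ is a modification of $E$ of type $\omega_i$ at $y_0$, fixed by $g$. They form a stack of dimension $\dim\mathcal G$, smooth over $Y_{\omega_i}(y_0)$. The triples with $E'\notin\Bun^\circ$ form a substack of smaller dimension, so they do not dominate any component of $\mathcal G$.

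By Lemma \ref{jets}, each component of $Z''$ therefore has a point all of whose translates of this kind lie in $Z^\circ$. These translations form a finite covering of the connected open subset of the component where $y_0$ is good. Hence all of them land in $Z''$.
\end{proof}

\subsection{The norm map}

Let $b(\psi)$ be the collection of values on $\psi$ of a set of real generators of $\CC[G]^G$. These are rational functions on $X$ with bounded poles. So $b$ maps $Z$ to a finite-dimensional vector space defined over $\R$. It is invariant under translations, and it is real on $Z_1$ and $Z_2$.

For very regular $\psi$, the torus $T_\psi$ and its element $\psi$ depend only on $b$, up to canonical isomorphism. Denote them by $T_b$ and $\gamma_b$. The set of bad points also depends only on $b$. If $b$ is real, then this set is $\tau$-stable and $(T_b,\gamma_b)$ is defined over $\R(X)$. Any rational isomorphism $E\dashrightarrow\sigma E$ which carries $\psi$ to $\sigma(\psi)$ is compatible with this real structure.

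Choose a semialgebraic set $S\subset X(\CC)$ which contains $\supp\bd$ and exactly one point of each $\tau$-orbit.

\begin{lemma}\label{norm}
For every real very regular $b$ there is $\delta\in T_b(\CC(X))$ such that $\delta\,\sigma(\delta)=\gamma_b$ and, for all $(E,\psi)\in Z$ with invariant $b$, the element $\delta$ is a regular automorphism of $E$ at the bad points of $\tau S$.
\end{lemma}

\begin{proof}
Since $X(\R)=\emptyset$, the Brauer groups of all finite extensions of $\R(X)$ vanish, by the theorems of Witt \cite{W} and Tsen. So every torus over $\R(X)$ has trivial $H^1$ \cite[Ch.~III, \S2]{Se}. The kernel of the norm from the Weil restriction of $T_b$ to $T_b$ is a torus. Hence $\gamma_b=\delta_0\sigma(\delta_0)$ for some $\delta_0$.

Tori over $\CC(X)$ satisfy weak approximation. Indeed, each is the quotient of a quasi-trivial torus by a torus, and this quotient map is onto on $\CC(\!(t)\!)$-points. Choose $a\in T_b(\CC(X))$ close to $\delta_0^{-1}$ at the bad points of $\tau S$ and close to $1$ at the bad points of $S$. Then $\delta=\delta_0\,a\,\sigma(a)^{-1}$ has norm $\gamma_b$ and is close to $1$ at the bad points of $\tau S$.

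Since $\gamma_b$ is very regular, Lagrange interpolation gives $\Ad\delta=1+\sum_mc_m(\Ad\gamma_b)^m$, where $c_m\in\CC(X)$ and $m$ is at most the number of roots. The poles of $(\Ad\psi)^m$ on $\ad E$ are bounded in terms of $\bd$. We can therefore arrange that the $c_m$ vanish to higher order at the bad points of $\tau S$. Then $\Ad\delta$ is an automorphism of $\ad E$ at these points. As $G$ is adjoint, the lemma follows.
\end{proof}

The conditions imposed in this proof are semialgebraic in $(b,\delta)$ when the degrees of the $c_m$ are bounded. So the set of real very regular $b$ is a countable disjoint union of Nash manifolds, on each of which we can choose $\delta=\delta(b)$ with the following property. The good points $y_1(b),\dots,y_n(b)\in\tau S$ at which $\delta$ has non-zero valuation are distinct and depend real-analytically on $b$, and these valuations, which are cocharacters, are locally constant. Fix such a choice.

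\subsection{Proof of Theorem \ref{identity}}

Let $(E,J,\psi)\in Z_1$ be very regular. Write $E_y$ for the restriction of $E$ to the formal disc at $y$, viewed as a lattice. Let $E^\delta$ be the bundle with the same generic fiber, with lattices $E_y$ for $y\in S$ and $\delta^{-1}E_y$ for $y\in\tau S$. Put $\varphi=J\delta$. Then $\sigma(\varphi)\varphi=\psi$. For $y\in\tau S$,
$$
\varphi(E^\delta_y)=J(E_y)=(\sigma E)_y=(\sigma E^\delta)_y.
$$
So $\varphi$ is an isomorphism at the points of $\tau S$, and $\sigma(\varphi)$ is one at the points of $S$. Hence $\varphi$ has the same type as $\psi$ on $S$, namely $\bd$. We set
$$
\Theta(E,J,\psi)=(E^\delta,\varphi)\in Z_2.
$$

Conversely, let $(E,\varphi)\in Z_2$ be very regular. Put $J=\varphi\delta^{-1}$, so that $\sigma(J)J=\psi\gamma_b^{-1}=1$. Replace $E_y$ by $\delta E_y$ for $y\in\tau S$. The same computation shows that $J$ becomes an isomorphism on $\tau S$, hence everywhere. This construction is inverse to $\Theta$. So $\Theta$ is a bijection between the very regular points of $Z_1$ and those of $Z_2$.

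By Lemma \ref{norm}, the lattices at bad points do not change. So $\Theta(z)$ is obtained from $z$ by translations at the points $y_m(b(z))$. Up to a null set, $Z_1\cap Z^\circ$ is a countable union of open sets on which
$$
\Theta(z)=\Phi\bigl(z,y_1(b(z)),\dots,y_n(b(z))\bigr),
$$
where $\Phi(z,y_1,\dots,y_n)\in Z'$ is the holomorphic map performing translations at the given points.

Extend $d\Theta$ complex-linearly to $T_zZ=T_zZ_1\otimes\CC$. Then $d\Theta=d_z\Phi\circ(1+\mathsf n)$, where $\mathsf n$ accounts for the motion of the points $y_m$. The image of $\mathsf n$ lies in $\ker db$, because translations preserve $b$. Also $\mathsf n$ vanishes on $\ker(db|_{T_zZ_1})\otimes\CC$, and this space is $\ker db$, because $b$ is real on $Z_1$. Hence $\mathsf n^2=0$ and $\det(1+\mathsf n)=1$.

By Lemma \ref{invariance}, $\Theta$ is therefore a volume-preserving local diffeomorphism to $Z_2$ on each of these open sets. Using its injectivity and Lemma \ref{dense}, we obtain
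$$
\vol(Z_1\cap Z^\circ)\le\vol(Z_2\cap Z')=\vol(Z_2\cap Z^\circ).
$$
The same argument for $\Theta^{-1}$ gives the opposite inequality. The theorem now follows from \eqref{vols}.\qed

\section{Proof of the main theorem}\label{proofs}

\subsection{Proof of Theorem \ref{bc}}

Hecke eigenvalues on $\cH_\R$ and on $\cH_\CC$ are real-analytic on $X(\CC)$, so they are determined by their restrictions to $\Omega$. Let $m(\beta)$ be the multiplicity of $\beta$ in $\cH_\R$.

By \eqref{sigma}, $\sigma$ permutes the Hecke eigenlines in $\cH_\CC$. It preserves the line of $\beta$ exactly when $\beta_{\theta\la}(\tau x)=\beta_\la(x)$ for all $\la$ and $x$. In this case call $\beta$ \emph{invariant}, and let $\varepsilon(\beta)=\pm1$ be the eigenvalue of $\sigma$ on the line. For all other $\beta$, put $\varepsilon(\beta)=0$.

Fix $\beta^0$ in either spectrum, and choose distinct $x_1,x_2\in\Omega$ with $\beta^0_\omega(x_i)\ne0$. With $N$ as in Theorem \ref{identity}, the numbers
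$$
a_\beta=\bigl(m(\beta)-\varepsilon(\beta)\bigr)\,\beta_\omega(x_1)^N\beta_\omega(x_2)^N
$$
are absolutely summable. By that theorem and \eqref{mult}, $\sum a_\beta P(\beta)=0$ for every monomial $P$ in the values $\beta_\la(x)$, $x\in\Omega\setminus\{x_1,x_2\}$.

These values are bounded functions of $\beta$. They separate the eigenvalues, and their set is closed under complex conjugation. By the Stone--Weierstrass theorem on a product of closed discs, the measure $\sum a_\beta\delta_\beta$ is zero. So $m(\beta^0)=\varepsilon(\beta^0)$. Since $m\ge0$, we conclude that $m(\beta^0)=1$ if $\beta^0$ is invariant, and $m(\beta^0)=0$ otherwise.\qed

\subsection{Proof of Theorem \ref{main}}

The pinned automorphism $\theta$ of $G_\CC$ acts on $\cH_\CC$ and carries $H_\la(x)$ to $H_{\theta\la}(x)$. By Lemma \ref{miura}(3), $\theta(c)\equiv c$ modulo $Z^\vee$. The group $(T^\vee/Z^\vee)^\theta$ is connected, because $\theta$ permutes the simple roots. So we may, and do, choose $c$ fixed by $\theta$.

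Let $(s,\rho)$ be a $\Gamma_0$-parameter with eigenvalue $\beta$, and let $\gamma\in\Gamma\setminus\Gamma_0$. The matrix $\gamma\in SL_2(\CC)$ has purely imaginary entries. So $j(\gamma,z)j(\gamma,\ol z)=-|j(\gamma,z)|^2$. The map $z\mapsto\gamma\ol z$ is a lift of $\tau$ to $\mathbb H$, and $\ol{\gamma\ol z}=\gamma z$. Define an oper curve on $\CC\setminus\R$ by
$$
s^\gamma_\la(w)=j(\gamma,w)^{n_\la}\bigl(\iota s(\gamma w)\bigr)_\la.
$$
By \eqref{sym} and the equality $(\iota\la)^*=\theta\la$,
\begin{align*}
\la(c)[s^\gamma(z),s^\gamma(\ol z)]_\la
&=\la(c)\,(-1)^{n_\la}|j(\gamma,z)|^{2n_\la}\,[s(\gamma z),s(\gamma\ol z)]_{\iota\la}\\
&=|j(\gamma,z)|^{2n_\la}\,\beta_{\theta\la}(\gamma\ol z).
\end{align*}
The right hand side is the value of $\beta_{\theta\la}$ at $\tau z$ in the conjugate coordinate. By Lemma \ref{miura}(3), $\beta$ is invariant if and only if $s^\gamma=gs$ for some $g\in G^\vee$, and this $g$ is then unique. Equivalently, $\rho$ extends to $\Gamma\to G^\vee\rtimes\Z/2$, non-trivially modulo $G^\vee$, so that \eqref{equiv} holds on all of $\Gamma$. The extension is a homomorphism by the uniqueness of $g$.

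Such a $\Gamma$-equivariant curve is determined by its restriction to $\mathbb H$ and by $\rho$. The restriction is an oper $\chi$ on $X(\CC)$, and $\rho$ is a descent of $\chi$. Conversely, fix an oper curve on $\mathbb H$ for $\chi$, with monodromy $\rho_\chi$. Any descent extends it to the lower half-plane by \eqref{equiv}. So Proposition \ref{cparam} and Theorem \ref{bc} give the required bijection. The algebra $D_G$ acts on the eigenline by $\chi$, by Corollary \ref{eigen}(2) and Lemma \ref{miura}(2).

Finally, the centralizer of $\rho_\chi$ is $Z^\vee$. So the descents of $\chi$, if there are any, form a torsor under the group of $e\in Z^\vee$ with $e\,\iota(e)=1$. Since $*$ inverts $Z^\vee$, this group is $(Z^\vee)^\theta$.\qed

\section{Remarks}

\begin{remark}
Theorems \ref{main}--\ref{complex} have a consequence whose statement involves no analysis. If an oper $\chi$ has a descent, then its monodromy is real, that is, $\rho_\chi\simeq\ol\rho_\chi$. The opers which have a descent form a closed discrete set.
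\end{remark}

\begin{remark}
If $X(\R)\ne\emptyset$, Theorem \ref{spectral} still gives the self-adjoint extension. It also identifies the spectrum with the set of opers for which the quantum Hitchin system has a non-zero solution in $\cD$. We do not describe this set in terms of monodromy. Lemma \ref{norm} fails in this case, because not every element of a real torus is a norm, and the twisted trace sees only the elements that are norms along the ovals. We have also not treated Hecke operators at real points, marked points, or groups with non-trivial center.
\end{remark}

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

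\bibitem[BK1]{BK1} A. Braverman, D. Kazhdan, \emph{Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. 184 (2006).

\bibitem[BK2]{BK2} A. Braverman, D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, arXiv:2112.08139.

\bibitem[CNSW]{CNSW} M. Christ, A. Nagel, E. Stein, S. Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999).

\bibitem[Cu]{Cu} M. Culler, \emph{Lifting representations to covering groups}, Adv. Math. 59 (1986).

\bibitem[DW]{DW} P. Dimakis, R. Wentworth, \emph{Discreteness of real $SL_n$-opers}, arXiv:2610.07453.

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel, D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, arXiv:1908.09677.

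\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel, D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).

\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel, D. Kazhdan, \emph{Analytic Langlands correspondence for $PGL_2$ on $\mathbb P^1$ with parabolic structures over local fields}, arXiv:2106.05243.

\bibitem[EFK4]{EFK4} P. Etingof, E. Frenkel, D. Kazhdan, \emph{A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.

\bibitem[FR]{FR} J. F{\ae}rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[Fa1]{Fa1} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. 48 (1983).

\bibitem[Fa2]{Fa2} G. Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).

\bibitem[Fr]{Fr} E. Frenkel, \emph{Gaudin model and opers}, arXiv:math/0407524.

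\bibitem[FN]{FN} E. Frenkel, B. C. Ng\^o, \emph{Geometrization of trace formulas}, arXiv:1004.5323.

\bibitem[GW]{GW} D. Gaiotto, E. Witten, \emph{Gauge theory and the analytic form of the geometric Langlands program}, arXiv:2107.01732.

\bibitem[GR]{GR} D. Gaitsgory, S. Raskin et al., \emph{Proof of the geometric Langlands conjecture I--V}; see Part I, Sect.~6, arXiv:2405.03599, and Part V, arXiv:2409.09856.

\bibitem[Ka]{Ka} M. Kashiwara, \emph{Regular holonomic $D$-modules and distributions on complex manifolds}, Adv. Stud. Pure Math. 8 (1987).

\bibitem[La]{La} R. Langlands, \emph{Base change for $GL(2)$}, Ann. of Math. Studies 96, 1980.

\bibitem[Lax]{Lax} P. Lax, \emph{Symmetrizable linear transformations}, Comm. Pure Appl. Math. 7 (1954).

\bibitem[P]{P} A. Polishchuk, \emph{Compactness of Hecke operators for $PGL_2$-bundles over local fields}, arXiv:2612.36478.

\bibitem[Ram]{Ram} A. Ramanathan, \emph{Moduli for principal bundles over algebraic curves I, II}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

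\bibitem[Ras]{Ras} S. Raskin, \emph{A geometric proof of the Feigin--Frenkel theorem}, arXiv:1106.3112.

\bibitem[RS]{RS} R. Richardson, P. Slodowy, \emph{Minimum vectors for real reductive algebraic groups}, J. London Math. Soc. 42 (1990).

\bibitem[SS]{SS} C. Sabbah, C. Schnell, \emph{The Mixed Hodge Module Project}, book draft.

\bibitem[Se]{Se} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[T]{T} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, arXiv:1707.07873.

\bibitem[W]{W} E. Witt, \emph{Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. Reine Angew. Math. 171 (1934).

\end{thebibliography}

\end{document}
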